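\documentclass[12pt]{amsart}

\usepackage{mathpazo}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title[Quotients of spaces with very few operators]{Amalgamations of quotients and the scalar-plus-compact property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a separable Banach space is a quotient of a space with a Schauder basis on which every operator is a scalar multiple of the identity plus a compact operator if and only if it contains no complemented copy of $\ell_1$. The quotient can be taken isometric, and the covering space can be taken hereditarily indecomposable if the given space contains no copy of $\ell_1$ at all. One covering space suffices for every analytic set of spaces without complemented copies of $\ell_1$. This characterizes the classes which admit a separable surjectively universal space that is not surjectively universal for all separable Banach spaces.
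\end{abstract}
\maketitle

\section{Introduction and the main results}

A Banach space is \emph{surjectively universal} for a class $\cC$ if every member of $\cC$ is isomorphic to one of its quotients. An infinite-dimensional Banach space is \emph{indecomposable} if it is not a topological direct sum of two infinite-dimensional subspaces, and \emph{hereditarily indecomposable} (HI) if all its infinite-dimensional subspaces are indecomposable. It has the \emph{scalar-plus-compact property} if every operator on it is a compact perturbation of a multiple of the identity. Such a space is indecomposable.

The amalgamation theory of S.~A.~Argyros and P.~Dodos \cite{AD} asks how small a universal space for a given class can be. For embeddings, Dodos \cite{D1} proved that a class lies in a separable space which does not contain every separable space if and only if it is covered by an analytic set of such spaces. O.~Kurka \cite{K1,K2} obtained isometric amalgamation theorems, first for spaces with a monotone basis and then for reflexive spaces and spaces with separable dual.

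We study the same question for quotients. A separable space has all separable spaces as quotients exactly when it contains a complemented copy of $\ell_1$. The same condition is an obvious obstruction to being a quotient of an indecomposable space, since every surjection onto $\ell_1$ splits. It is therefore natural to ask whether this is the only obstruction, both to amalgamation and to the existence of a covering space with few operators.

The first HI space was constructed by W.~T.~Gowers and B.~Maurey \cite{GM}. Argyros and V.~Felouzis \cite{AF} found that HI spaces can have classical quotients, and Argyros and Th.~Raikoftsalis \cite{AR} represented every separable reflexive space as a quotient of a reflexive HI space. The most general results in these two directions that we know of require the absence of all copies of $\ell_1$.

\begin{theorem}[\cite{AT}, \cite{D2}] \label{thmknown}
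{\rm (a)} Every separable Banach space not containing $\ell_1$ is a quotient of a separable HI space.

{\rm (b)} For every analytic set of separable Banach spaces not containing $\ell_1$, there is a separable surjectively universal space not containing $\ell_1$.
\end{theorem}

The scalar-plus-compact problem was solved by Argyros and R.~Haydon \cite{AH}. Their space and the later examples in \cite{seven,MPS,AM} are $\mathcal{L}_\infty$-spaces, and this restricts their quotients severely. The dual of such a quotient has cotype $2$, so even $\ell_p$ with $1<p<2$ is out of reach.

We show that complemented copies of $\ell_1$ are the only obstruction, even if the scalar-plus-compact property is required.

\begin{theorem} \label{thmmain}
For a separable Banach space $X$, the following are equivalent:

{\rm (i)} $X$ contains no complemented copy of $\ell_1$,

{\rm (ii)} $X$ is a quotient of a separable indecomposable Banach space,

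{\rm (iii)} $X$ is isometric to a quotient of a Banach space $Z$ which has a bimonotone basis and the scalar-plus-compact property.

\noindent If $X$ contains no copy of $\ell_1$, then $Z$ can be chosen to be HI.
\end{theorem}

\begin{theorem} \label{thmamalg}
For a class $\cC$ of separable Banach spaces, the following are equivalent:

{\rm (i)} some separable Banach space is surjectively universal for $\cC$ but not for all separable Banach spaces,

{\rm (ii)} up to isometry, $\cC$ is contained in an analytic set of spaces with no complemented copy of $\ell_1$,

{\rm (iii)} there is a Banach space with a bimonotone basis and the scalar-plus-compact property such that every member of $\cC$ is isometric to one of its quotients.
\end{theorem}

Some comments on these results are in order.

(I) Theorem~\ref{thmamalg} is the counterpart for quotients of the theorem of Dodos \cite{D1}. It gives, for instance, a single space with the scalar-plus-compact property whose isometric quotients include all separable super-reflexive spaces and all separable $\mathcal{L}_\infty$-spaces.

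(II) A quotient of an HI space cannot contain $\ell_1$, so the last assertion of Theorem~\ref{thmmain} is optimal. It strengthens Theorem~\ref{thmknown}(a). Together with Theorem~\ref{thmknown}(b), it provides a surjectively universal HI space with the scalar-plus-compact property for every analytic set of spaces not containing $\ell_1$. Our spaces are never reflexive, so the result of \cite{AR} is not recovered.

(III) For subspaces, the role of complemented copies of $\ell_1$ is played by $c_0$ (see the problem stated in \cite{AR}), but the analogue of (i)$\Rightarrow$(iii) in Theorem~\ref{thmmain} is false. Indeed, let $Z\supset\ell_1\oplus\ell_2$. The inclusion $\ell_1\to\ell_2$ is $2$-summing, and so it extends to $Z$. This gives a weakly compact, non-compact operator on the non-reflexive space $Z$.

(IV) The norm of $Z$ is a mixed Tsirelson norm \cite{Sch,ADel} with the coding of Maurey and Rosenthal \cite{MR,GM}. The quotient map and the use of families of large rank follow \cite{AT}. The rapidly increasing sequences of \cite{GM,AH} appear below as flat sequences, and our chains and the splitting of a vector according to weights are adapted from \cite{AH}. The new ingredient replaces the $\mathcal{L}_\infty$-structure of \cite{AH}. Each chain owns a coordinate on every later level, and its functional adds up these coordinates. Consequently, a correction supported on a single level makes an arbitrary block vector flat on all chains (Lemma~\ref{closing}). This is compatible with an ordinary Tsirelson operation, which we need in order to exclude non-compact operators factoring through $X$.

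\section{Preliminaries}

All Banach spaces are real and all operators are bounded and linear. A \emph{metric surjection} is an operator which maps the open unit ball onto the open unit ball. Separable Banach spaces are coded as closed subspaces of $C([0,1])$, and the set of these carries the Effros--Borel structure. For descriptive set theory we refer to \cite{Ke}.

We use the following classical results.

\begin{fact}[\cite{BP}] \label{factbp}
A Banach space contains no copy of $c_0$ if and only if every sequence $(x_n)$ in it with $\sup_{N,\pm}\|\sum_{n\le N}\pm x_n\|<\infty$ tends to $0$. A Banach space $X$ contains a complemented copy of $\ell_1$ if and only if $X^*$ contains $c_0$.
\end{fact}

\begin{fact}[\cite{HJ,Kw}] \label{factkw}
Let $(x_n)$ be a sequence in a Banach space not containing $c_0$, and let $\e_n$ be independent uniform signs. If $\sup_N\mathbb{E}\|\sum_{n\le N}\e_nx_n\|<\infty$, then $\sum_n\e_nx_n$ converges almost surely. In particular, $x_n\to0$.
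\end{fact}

A \emph{spread} of $\{s_1<\dots<s_n\}\subset\N$ is a set $\{t_1<\dots<t_n\}$ with $t_r\ge s_r$ for all $r$. A family of finite subsets of $\N$ is \emph{regular} if it is compact in $2^\N$ and closed under subsets and spreads. If $\mathcal{A}$ and $\mathcal{B}$ are regular, then so are $\mathcal{A}\cup\mathcal{B}$, $\{A\cup B:A\in\mathcal{A},B\in\mathcal{B}\}$ and
$$ \mathcal{A}[\mathcal{B}]=\Big\{\bigcup_{r=1}^sE_r:\ E_1<\dots<E_s,\ E_r\in\mathcal{B},\ \{\min E_r\}_{r=1}^s\in\mathcal{A}\Big\}. $$
The Schreier families $\cS_\alpha$, $\alpha<\omega_1$, are regular, and the rank of $\cS_\alpha$ as a tree under end-extension is at least $\alpha$ \cite{AA}.

A \emph{probability vector} is a finitely supported probability measure on $\N$.

\begin{fact}[\cite{Pt}] \label{factptak}
Let $\mathcal{A}$ be a compact family of finite subsets of $\N$ and let $\theta>0$. Every infinite subset of $\N$ supports a probability vector $a$ such that $a(E)\le\theta$ for all $E\in\mathcal{A}$.
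\end{fact}

\begin{lemma} \label{hull}
Let $\mathcal{A}$ be a family of finite subsets of $\N$ which is closed under subsets, and suppose that no infinite set has all its finite subsets in $\mathcal{A}$. Then the spreads of members of $\mathcal{A}$ form a regular family.
\end{lemma}

\begin{proof}
Only compactness is in question. If it fails, then there is an infinite set $\{t_1<t_2<\dots\}$ such that each $\{t_1,\dots,t_n\}$ is a spread of some $F_n\in\mathcal{A}$. The $r$-th element of $F_n$ is at most $t_r$. Hence a subsequence of $(F_n)$ converges to an infinite set, and all finite subsets of that set belong to $\mathcal{A}$.
\end{proof}

\begin{lemma} \label{index}
Let $X$ be a separable Banach space with no complemented copy of $\ell_1$. There is a regular family $\cS$ with the following properties.

{\rm (a)} No sequence $(x_k^*)$ in $X^*$ satisfies both $\inf_k\|x_k^*\|>0$ and $\sup_{F\in\cS,\pm}\|\sum_{k\in F}\pm x_k^*\|<\infty$.

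{\rm (b)} If $X$ does not contain $\ell_1$, then no bounded sequence $(x_k)$ in $X$ satisfies $\|\sum_{k\in F}c_kx_k\|\ge\sum_{k\in F}|c_k|$ for all $F\in\cS$ and all scalars $c_k$.
\end{lemma}

\begin{proof}
For $C\in\N$, consider the tree of finite sequences in $CB_{X^*}$ whose terms have norm at least $1$ and whose signed sums have norm at most $C$. It is Borel for the weak$^*$ topology, and it is well-founded by Fact~\ref{factbp}. An analytic well-founded relation has countable rank \cite[(31.1)]{Ke}. If $X$ does not contain $\ell_1$, the same applies to the tree of finite sequences in $CB_X$ which satisfy the lower $\ell_1$-estimate with constant $1$.

Let $\alpha<\omega_1$ exceed the ranks of all these trees, and put $\cS=\cS_\alpha$. A sequence as in (a) or (b) would give, after scaling, a strictly monotone map from $\cS_\alpha$ into one of the trees.
\end{proof}

\section{The construction of the space}

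Until the end of Section~\ref{sec:main}, $X\ne\{0\}$ is a separable Banach space with no complemented copy of $\ell_1$, and $\cS$ is given by Lemma~\ref{index}. We fix a sequence $(y_n)$ in $S_X$ all of whose tails are dense in $S_X$, and a sequence $(y_i^*)$ in $B_{X^*}$ with $\|x\|=\sup_i|y_i^*(x)|$ for every $x\in X$.

\begin{definition} \label{def:families}
For $j\ge0$, put
$$ m_j=2^{2^j},\qquad d_j=2^{j+1},\qquad \theta_j=m_j^{-2}=m_{j+1}^{-1}=2^{-d_j}. $$
Let $\cG_0=\{F\cup F':F\in\cS,\ |F'|\le3\}$. Suppose that $j\ge1$ and that a regular family $\cG_{j-1}$ has been defined. Let $\cH_{j,0}$ consist of the sets with at most three elements, and let
$$ \cH_{j,d+1}=\big\{F\cup G\cup E:\ |F|\le2,\ G\in\cG_{j-1},\ E\in\cG_{j-1}[\cH_{j,d}]\big\}. $$
These families are regular and increase with $d$. A probability vector $a$ is \emph{$j$-small} if $a(E)\le\theta_j$ for every $E\in\cH_{j,d_j+2}$.

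Let $\cG_j$ be a regular family which contains $\cH_{j,d_j+2}$ and every finite set $F$ such that $F\setminus\{\min F,\max F\}$ supports no $j$-small probability vector. It exists by Fact~\ref{factptak} and Lemma~\ref{hull}. Note that $\cG_{j-1}\subset\cH_{j,1}\subset\cG_j$.
\end{definition}

The next fact follows at once from this definition and Fact~\ref{factptak}.

\begin{fact} \label{factstop}
Let $j\ge1$ and $p_0<p_1<\dots$. There is a least $n$ such that $\{p_1,\dots,p_n\}$ supports a $j$-small probability vector. For $1\le k\le n$ and every $p>p_{k-1}$, the set $\{p_0,\dots,p_{k-1},p\}$ belongs to $\cG_j$.
\end{fact}

Our basis will be indexed by a disjoint union $\Omega=\bigcup_n\Omega_n$ of finite \emph{levels}. We order $\Omega$ level by level, with an arbitrary order inside each level. The unit vectors and coordinate functionals are denoted by $e_\omega$ and $e_\omega^*$, and $P_n$ is the projection onto the first $n$ levels. A vector or a functional \emph{lives in $(p,p']$} if it is supported by $\Omega_{p+1}\cup\dots\cup\Omega_{p'}$. It \emph{lives above $p$} if this holds for some $p'$.

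\begin{definition} \label{def:Z}
We define recursively the levels $\Omega_n$, finite sets $K_n$ of functionals and finite sets $\Gamma_n$ of \emph{chains}. A chain $\xi$ has a \emph{weight} $w(\xi)\in\N$, a finite set of \emph{cuts}, the largest of which is $\rank\xi$, a \emph{code} $\sigma(\xi)$, and a functional $f_\xi$ on $c_{00}(\Omega)$. Let $K_0=\Gamma_0=\emptyset$. Step $n$ has four parts.

(1) Put $\Omega_n=\{n\}\cup\{(\xi,n):\xi\in\Gamma_{n-1}\}$. The linear map $Q:c_{00}(\Omega)\to X$ is given on this level by $Qe_n=y_n$ and $Qe_{\xi,n}=0$.

(2) The set $K_n$ consists of the restrictions of $\pm f$ to intervals of $\Omega_1\cup\dots\cup\Omega_n$, where $f$ is one of the following \emph{full} functionals:
\begin{itemize}
\item[(a)] $y_i^*Q$, where $i\le n$;
\item[(b)] $\frac12(b_1+\dots+b_s)$, where $\{t_0<\dots<t_s\}\in\cG_0$ and $b_r\in K_{n-1}$ lives in $(t_{r-1},t_r]$;
\item[(c)] $f_\xi$, where $\xi\in\Gamma_{n-1}$.
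\end{itemize}
A functional in (b) is said to have weight $0$, cuts $t_r$ and \emph{increments} $b_r$.

(3) The set $\Gamma_n$ consists of $\Gamma_{n-1}$ and the following chains of rank $n$. First, for $1\le j\le n$, there is a \emph{root} $\gamma=(j,n)$. It has weight $j$ and the single cut $n$, and
$$ f_\gamma=\sum_{l>n}e^*_{\gamma,l}. $$
Next, let $\xi\in\Gamma_{n-1}$ have weight $j$, and suppose that its cuts together with $n$ form a member of $\cG_j$. The \emph{successors} of $\xi$ of rank $n$ are
\begin{itemize}
\item for even $j$, all $\gamma=(\xi,b,n)$ where $b\in K_n$ lives in $(\rank\xi,n]$;
\item for odd $j$, all $\gamma=(\xi,\e,\eta,n)$ where $\e=\pm1$, $\eta\in\Gamma_{n-1}$ and $w(\eta)=\sigma(\xi)$. In this case, we put $b=\e f_\eta P_n$ and say that $b$ is \emph{based on $\eta$}.
\end{itemize}
A successor $\gamma$ has weight $j$. Its cuts are those of $\xi$ together with $n$, its increments are those of $\xi$ together with $b$, and
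$$ f_\gamma=f_\xi P_n+\frac1{m_j}\,b+\sum_{l>n}e^*_{\gamma,l}. $$

(4) The new chains receive distinct even codes which are greater than $n$ and have not been used before.

Finally, let $K=\bigcup_nK_n$, and let $Z$ be the completion of $c_{00}(\Omega)$ under the norm $\|z\|=\sup_{f\in K}|f(z)|$. This supremum is finite by Lemma~\ref{onelevel} below.
\end{definition}

The sets $K_n$ increase with $n$. Every chain $\xi$ arises from a root through a unique sequence of successors $\xi_0,\xi_1,\dots,\xi_s=\xi$, which we call its \emph{initial parts}.

\begin{fact} \label{factchain}
Let $\xi$ be a chain of weight $j$ with initial parts $\xi_0,\dots,\xi_s$, cuts $t_0<\dots<t_s$ and increments $b_1,\dots,b_s$. Then

{\rm (i)} $t_0\ge j$ and $f_\xi P_{t_0}=0$,

{\rm (ii)} $b_r\in K_{t_r}$ lives in $(t_{r-1},t_r]$,

{\rm (iii)} $f_\xi P_{t_r}=f_{\xi_{r-1}}P_{t_r}+b_r/m_j$ for $1\le r\le s$,

{\rm (iv)} $f_\xi$ coincides with $e^*_{\xi,l}$ on every level $l>t_s$.
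\end{fact}

\begin{proof}
This follows by induction on the rank. For odd $j$, assertion (ii) uses (i) for the chain on which $b_r$ is based, whose weight is $\sigma(\xi_{r-1})>t_{r-1}$.
\end{proof}

A \emph{correction on level $n$} is a vector $u=\sum_{\xi\in\Gamma_{n-1}}u(\xi)e_{\xi,n}$ with $|u(\xi)|\le1$ for all $\xi$.

\begin{lemma} \label{onelevel}
{\rm (a)} We have $\|e_n\|=1$ and $|f_\xi(e_n)|\le1/m_{w(\xi)}$ for every chain $\xi$. If $n>\rank\xi$, then $f_\xi(e_n)=0$.

{\rm (b)} A correction $u$ on level $n$ satisfies $\|u\|\le2$, $Qu=0$ and $f_\xi(u)=u(\xi)$ for $\xi\in\Gamma_{n-1}$. If $u$ vanishes on all chains of weight $h$, then $|f_\xi(u)|\le2/m_h$ for every chain $\xi$ of weight $h$.
\end{lemma}

\begin{proof}
At most one increment $b$ of a full functional meets level $n$. On this level, a functional of weight $0$ is therefore $0$ or $b/2$. By Fact~\ref{factchain}, the functional of a chain of weight $h$ is $0$, $e^*_{\zeta,n}$ or $e^*_{\zeta,n}+b/m_h$ there, where $\zeta$ is an initial part of the chain. A restriction of a correction is again a correction. Hence induction on $l$ gives $|f(e_n)|\le1$ and $|f(u)|\le2$ for all $f\in K_l$ and all corrections $u$. The remaining assertions follow from the same description and from $\sup_i|y_i^*(Qe_n)|=1$.
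\end{proof}

\begin{fact} \label{factbasic}
{\rm (a)} The system $(e_\omega)$ is a bimonotone basis of $Z$, every full functional has norm at most $1$, and $Q$ extends to a metric surjection of $Z$ onto $X$.

{\rm (b)} Let $1\le t_0<t_1<\dots$, and let $b_k\in K$ live in $(t_{k-1},t_k]$. If $F\in\cS$ or $|F|\le2$, then $\frac12\sum_{k\in F}\pm b_k\in K$.
\end{fact}

\begin{proof}
(a) The set $K$ is closed under restrictions to intervals, and it contains the restrictions of all full functionals to finite intervals. The functionals $y_i^*Q$ give $\|Q\|\le1$, and $Q$ maps the normalized vectors $e_n$ onto a dense subset of $S_X$.

(b) The set $\{t_0\}\cup\{t_k:k\in F\}$ belongs to $\cG_0$.
\end{proof}

The following lemma is the reason for introducing the coordinates $(\xi,n)$.

\begin{lemma} \label{closing}
Let $z\in B_Z$ live in $(0,n-1]$, and let $u$ be the correction on level $n$ given by $u(\xi)=f_\xi(z)$. Then $f_\xi(z-u)=0$ for $\xi\in\Gamma_{n-1}$, and $|f_\xi(z-u)|\le3/m_{w(\xi)}$ for every chain $\xi$.
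\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{onelevel}(b). Let $\rank\xi\ge n$, and use the notation of Fact~\ref{factchain}. If $t_0\ge n$, then $f_\xi(z-u)=0$. Otherwise, $t_{r-1}<n\le t_r$ for some $r$. Then $\xi_{r-1}\in\Gamma_{n-1}$, and Fact~\ref{factchain}(iii) gives $f_\xi(z-u)=b_r(z-u)/m_{w(\xi)}$. It remains to note that $\|z-u\|\le3$.
\end{proof}

\section{Estimates of averages}

\begin{definition} \label{def:average}
Let $j\ge1$. A \emph{$j$-average} is a vector $x=\sum_{k=1}^na_kx_k$, given together with integers $p_0<\dots<p_n$, such that
\begin{itemize}
\item $x_k\in B_Z$ lives in $(p_{k-1},p_k]$,
\item $|f_\zeta(x_k)|\le\theta_j$ for every $\zeta\in\Gamma_{p_{k-1}}$,
\item the masses $a_k$ placed at the points $p_k$ form a $j$-small probability vector.
\end{itemize}
For $I\subset\{1,\dots,n\}$, we write $x_I=\sum_{k\in I}a_kx_k$, $a(I)=\sum_{k\in I}a_k$ and
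$$ N_d(I)=\max\big\{a(E):E\subset I,\ \{p_k:k\in E\}\in\cH_{j,d}\big\}. $$
Thus, $N_d(I)\le\theta_j$ for $d\le d_j+2$.
\end{definition}

\begin{lemma} \label{onestep}
Let $x$ be a $j$-average and let $I\subset\{1,\dots,n\}$ be an interval. Let $f$ be a full functional of weight $h$, $0\le h<j$, with cuts $t_0<\dots<t_s$ and increments $b_1,\dots,b_s$. Put
\begin{align*}
G&=\{k\in I:p_{k-1}<t_r<p_k\text{ for some }r\},\\
I_r&=\{k\in I:t_{r-1}\le p_{k-1},\ p_k\le t_r\},\qquad 1\le r\le s.
\end{align*}
Then
\begin{equation} \label{eqstep}
|f(x_I)|\le\theta_j\,a(I)+a(G)+\frac1{m_h}\sum_{r=1}^s|b_r(x_{I_r})|.
\end{equation}
Moreover, if $F$ is a set of at most two indices outside $I$, then
\begin{equation} \label{eqN}
a(F)+a(G)+\sum_{r=1}^sN_d(I_r)\le N_{d+1}(I\cup F),\qquad d\ge0.
\end{equation}
\end{lemma}

\begin{proof}
For $k\in G$, we use $|f(x_k)|\le1$. Let $f=f_\xi$. If $k\in I_r$, then
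$$ f(x_k)=f_{\xi_{r-1}}(x_k)+b_r(x_k)/m_h, $$
and the first term is at most $\theta_j$ in absolute value, because $\xi_{r-1}\in\Gamma_{p_{k-1}}$. For the remaining indices, either $p_k\le t_0$ and $f(x_k)=0$, or $t_s\le p_{k-1}$ and $|f(x_k)|\le\theta_j$. This proves \eqref{eqstep} for chains. For weight $0$, the argument is the same, without the terms bounded by $\theta_j$.

The cuts form a member of $\cG_{j-1}$. The set $\{p_k:k\in G\}$ is a spread of a subset of the cuts, and so is every set obtained by picking at most one $p_k$, $k\in I_r$, for each $r$. Since $F,G,I_1,\dots,I_s$ are disjoint, \eqref{eqN} follows from the definition of $\cH_{j,d+1}$.
\end{proof}

\begin{lemma} \label{upper}
Let $x$ be a $j$-average with $\|Qx_k\|\le\theta_j$ for all $k$, and let $B\ge\theta_j$. Suppose that, for every chain $\xi$ of weight at least $j$, the inequality $|f_\xi(x_k)|\le B$ fails for at most one $k$. Then $\|x\|\le4B$. Moreover, for every chain $\xi$ of weight $h<j$ and every interval $I$,
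\begin{equation} \label{eqlight}
|f_\xi(x_I)|\le\Big(\theta_j+\frac{3B}{m_h}\Big)a(I)+N_{d_j+1}(I).
\end{equation}
\end{lemma}

\begin{proof}
We prove by induction on $d$ that all intervals $I$ satisfy
\begin{equation} \label{eqind}
\|x_I\|\le(2B+2^{-d})\,a(I)+N_d(I).
\end{equation}
This is trivial for $d=0$. Assume it for $d$, and let $g\in K$ be the restriction of a full functional $\pm f$ to an interval of $\Omega$. There are an interval $I'\subset I$ and a set $F\subset I\setminus I'$ with $|F|\le2$ such that $|g(x_I)|\le|f(x_{I'})|+a(F)$.

If $f=y_i^*Q$ or $f$ has weight at least $j$, then $|f(x_k)|\le B$ with at most one exception. Thus, $|g(x_I)|\le Ba(I)+N_0(I)$. If $f$ has weight less than $j$, we apply Lemma~\ref{onestep} to $I'$ and the induction hypothesis to the intervals $I'_r$. We obtain
$$ |g(x_I)|\le\Big(\theta_j+\frac{2B+2^{-d}}2\Big)a(I)+N_{d+1}(I). $$
In both cases, \eqref{eqind} holds for $d+1$.

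For $d=d_j$, we get $\|x_I\|\le3Ba(I)+N_{d_j}(I)$. This implies $\|x\|\le4B$, and one more application of Lemma~\ref{onestep} gives \eqref{eqlight}.
\end{proof}

\section{Flat sequences}

\begin{definition}
A sequence of vectors or functionals is \emph{escaping} if, for every $p$, all but finitely many of its terms live above $p$. A bounded escaping sequence $(x_k)$ of finitely supported vectors is \emph{flat} if
\begin{itemize}
\item $\|Qx_k\|\to0$, and $f_\xi(x_k)\to0$ for every chain $\xi$,
\item there is a constant $C$ such that, for every $h\in\N$ and all sufficiently large $k$, we have $|f_\xi(x_k)|\le C/m_h$ for all chains $\xi$ of weight $h$.
\end{itemize}
\end{definition}

Sums, subsequences and bounded multiples of flat sequences are flat. We are going to show that, asymptotically, an operator cannot move a flat sequence off the lines spanned by its terms.

\begin{lemma} \label{extend}
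Let $\xi$ be a chain of weight $j$ whose cuts, together with any larger integer, form a member of $\cG_j$. If $j$ is even, let $g\in K$ live above $\rank\xi$. If $j$ is odd, let $g=f_\eta$ for a chain $\eta$ of weight $\sigma(\xi)$. Suppose that $z\in Z$ and $g(z)>\delta$.

Then there is a sign $\e$ such that, for all large $p$, the chain $\xi$ has a successor $\gamma$ of rank $p$ with last increment $\e gP_p$ (based on $\eta$ if $j$ is odd), and
$$ f_\zeta(\e z)>\delta/m_j $$
for every chain $\zeta$ having $\gamma$ as an initial part.
\end{lemma}

\begin{proof}
Choose $\e$ with $\e f_\xi(z)\ge0$. The successor exists for all large $p$ by Definition~\ref{def:Z}. By Fact~\ref{factchain}(iii),
$$ f_\zeta(\e z)\ge\e f_\xi(P_pz)+\frac{g(P_pz)}{m_j}-\|z-P_pz\|. $$
The right-hand side does not depend on $\zeta$, and its limit as $p\to\infty$ exceeds $\delta/m_j$.
\end{proof}

\begin{proposition} \label{rigid}
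Let $Y$ be a subspace of $Z$ and let $T:Y\to Z$ be an operator. Let $(z_l)$ be a flat sequence in $Y$, and let $(b_l)$ be an escaping sequence in $K$ with $b_l(z_l)\to0$. Then $b_l(Tz_l)\to0$.
\end{proposition}

\begin{proof}
Assume the contrary. After passing to a subsequence, changing signs and scaling, we may suppose that $\|T\|\le1$, $\|z_l\|\le1$, the sequence is flat with $C=1$, and $b_l(Tz_l)>\delta>0$ for all $l$.

\smallskip
\noindent\emph{Step 1.} We claim that, for every even $j\ge2$, there are a vector $v_j\in Y$ living above $j$ and a chain $\eta_j$ of weight $j$ such that

(A) $\|v_j\|\le4$ and $f_{\eta_j}(Tv_j)>\delta$,

(B) $\|Qv_j\|\le1/m_j$, and $|f_\zeta(v_j)|\le1/m_j$ for $\zeta\in\Gamma_j$,

(C) $|f_\xi(v_j)|\le5/m_h$ for every chain $\xi$ of weight $h<j$,

(D) $|f_\xi(v_j)|\le6\theta_i$ if $\xi$ has odd weight $i<j$ and none of its increments is based on a chain of weight $j$ other than $\eta_j$.

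Start with $p_0=j$ and the root $\gamma_0=(j,j)$. Suppose that a chain $\gamma_{k-1}$ with cuts $p_0,\dots,p_{k-1}$ has been chosen. By flatness, there is a pair $(x_k,g_k)$ among the pairs $(z_l,b_l)$ such that both its members live above $p_{k-1}$ and
\begin{gather*}
\|Qx_k\|\le\theta_j,\qquad |g_k(x_k)|\le\theta_j,\qquad |f_\zeta(x_k)|\le\theta_j\ \ (\zeta\in\Gamma_{p_{k-1}}),\\
|f_\xi(x_k)|\le1/m_{w(\xi)}\quad\text{whenever }w(\xi)\le p_{k-1}.
\end{gather*}
Lemma~\ref{extend}, applied to $\gamma_{k-1}$, $g_k$ and $Tx_k$, provides a sign $\e_k$ and a successor $\gamma_k$. We take its rank $p_k$ so large that $x_k$ and $g_k$ live in $(p_{k-1},p_k]$. We stop at the first $n$ for which $\{p_1,\dots,p_n\}$ supports a $j$-small probability vector $(a_k)$. By Fact~\ref{factstop}, all the steps up to $n$ are allowed and the process does stop.

Then $x=\sum_{k\le n}a_k\e_kx_k$ is a $j$-average. Put $v_j=m_jx$ and $\eta_j=\gamma_n$. We have (B) and $f_{\eta_j}(Tv_j)>\delta$. Also, by Fact~\ref{factchain}(iii),
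\begin{equation} \label{eqown}
|f_{\eta_j}(x_k)|\le|f_{\gamma_{k-1}}(x_k)|+|g_k(x_k)|/m_j\le2\theta_j.
\end{equation}
Let $\xi$ be a chain of weight $h$. If $p_k\le h$, then $f_\xi(x_k)=0$ by Fact~\ref{factchain}(i). If $h\le p_{k-1}$, then $|f_\xi(x_k)|\le1/m_h$. Hence
\begin{equation} \label{eqheavy}
|f_\xi(x_k)|\le1/m_h\quad\text{for all $k$ with at most one exception.}
\end{equation}
So Lemma~\ref{upper} applies with $B=1/m_j$. It gives $\|v_j\|\le4$ and, for $h<j$, the bound $|f_\xi(v_j)|\le2/m_j+3/m_h$. This proves (A) and (C).

Let $\xi$ be as in (D), and apply Lemma~\ref{onestep} to $f_\xi$ and $I=\{1,\dots,n\}$. The $r$-th increment of $\xi$ is based on a chain $\zeta_r$ of weight greater than $i$, and it acts on $x_{I_r}$ as $\pm f_{\zeta_r}$. We have
$$ |f_{\zeta_r}(x_{I_r})|\le\frac{4\,a(I_r)}{m_im_j}+N_{d_j+1}(I_r). $$
Indeed, this follows from \eqref{eqlight} if $w(\zeta_r)<j$, from \eqref{eqheavy} if $w(\zeta_r)>j$, and from \eqref{eqown} if $\zeta_r=\eta_j$. Now \eqref{eqstep}, \eqref{eqN} and $m_j\ge m_i^2$ yield
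$$ |f_\xi(x)|\le\theta_j+\frac4{m_i^2m_j}+N_{d_j+2}(I)\le\frac{6}{m_i^2m_j}, $$
which is (D).

\smallskip
\noindent\emph{Step 2.} Fix an odd $i$. We repeat the construction, now starting with $p_0=i$ and the root $\gamma_0=(i,i)$. Given $\gamma_{k-1}$ of rank $p_{k-1}$, put $j_k=\sigma(\gamma_{k-1})$. This number is even and $j_k>p_{k-1}\ge i$. Lemma~\ref{extend}, applied to $\gamma_{k-1}$, $f_{\eta_{j_k}}$ and $Tv_{j_k}$, provides a sign $\e_k$ and a successor $\gamma_k$ whose last increment is based on $\eta_{j_k}$. We take its rank $p_k$ so large that $v_{j_k}$ lives in $(p_{k-1},p_k]$. We stop when $\{p_1,\dots,p_n\}$ supports an $i$-small probability vector $(a_k)$.

By (A) and (B), the vector $v=\sum_{k\le n}a_k\e_kv_{j_k}/6$ is an $i$-average whose terms satisfy $\|Qv_{j_k}\|\le\theta_i$. By the choice of the successors,
\begin{equation} \label{eqlower}
\|v\|\ge f_{\gamma_n}(Tv)>\frac{\delta}{6m_i}.
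\end{equation}
We check the remaining assumption of Lemma~\ref{upper} with $B=\theta_i$. Let $\xi$ be a chain of weight $h\ge i$.Suppose that $h>i$. Then $f_\xi(v_{j_k})=0$ if $p_k\le h$. If $h\le p_{k-1}$, then $h<j_k$, and (C) gives $|f_\xi(v_{j_k})|\le5\theta_i$. At most one $k$ is left.

Suppose that $h=i$, and that (D) does not apply to $\xi$ and $j_k$. Then an increment of $\xi$ is based on a chain of weight $j_k$ other than $\eta_{j_k}$. Since $\sigma$ is injective, $\gamma_{k-1}$ is an initial part of $\xi$, while $\gamma_k$ is not. This happens for at most one $k$. For all other $k$, we have $|f_\xi(v_{j_k})|\le6\theta_i$.

Lemma~\ref{upper} now gives $\|v\|\le4/m_i^2$. Together with \eqref{eqlower}, this means that $\delta m_i<24$ for every odd $i$, which is impossible.
\end{proof}

\section{Operators on the space} \label{sec:main}

\begin{lemma} \label{scalar}
For every operator $T:Z\to Z$, there is a scalar $\lambda$ such that $b_k((T-\lambda I)x_k)\to0$ whenever $(x_k)$ is flat and $(b_k)$ is an escaping sequence in $K$.
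\end{lemma}

\begin{proof}
Let $\rho_l$ be the root $(1,l)$, and put $z_l=e_{\rho_l,l+1}$ and $z_l^*=e^*_{\rho_l,l+1}$. Then $z_l^*\in K$ by Fact~\ref{factchain}(iv), $z_l^*(z_l)=1$, and $(z_l)$ is flat by Lemma~\ref{onelevel}(b). Let $\lambda$ be a cluster point of $z_l^*(Tz_l)$.

Let $(x_k)$ and $(b_k)$ be given. It is enough to treat the case where $b_k(x_k)$ converges to some $c$. Choose $l_1<l_2<\dots$ such that $z^*_{l_k}(Tz_{l_k})\to\lambda$ and both $x_k$ and $b_k$ live in $(0,l_k]$. By Fact~\ref{factbasic}(b), $\frac12(b_k+z^*_{l_k})\in K$ for large $k$. Proposition~\ref{rigid} applies to each of the three sequences of pairs
$$ \big(x_k-cz_{l_k},\ \tfrac12(b_k+z^*_{l_k})\big),\qquad (x_k,z^*_{l_k}),\qquad (z_{l_k},b_k). $$
The three conclusions together give $b_k(Tx_k)\to c\lambda$.
\end{proof}

The assumption on $X$ enters in the first step of the next proof.

\begin{proposition} \label{spc}
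The space $Z$ has the scalar-plus-compact property.
\end{proposition}

\begin{proof}
Let $T:Z\to Z$ be an operator, and put $R=T-\lambda I$, where $\lambda$ is given by Lemma~\ref{scalar}. Fix an escaping sequence $(b_k)$ in $K$, and put $g_k=b_kR$. Then $g_k\to0$ in the weak$^*$ topology. Call a sequence $(z_k)$ \emph{negligible} if $g_k(z_k)\to0$. Flat sequences are negligible, and the same is true along every subsequence of $(g_k)$. We show that every bounded escaping sequence is negligible.

\smallskip
\noindent\emph{Step 1: $(e_{n_k})$ is negligible if $n_k\to\infty$.} Let $V_p=\operatorname{span}\{e_n:n>p\}$, and let $\|\cdot\|_1$ denote the sum of the absolute values of the coordinates. For every $\e>0$, there is a $p$ such that
\begin{equation} \label{eqac}
|g_k(z)|\le\e\|z\|_1+\|R\|\,\|Qz\|,\qquad k\ge p,\ z\in V_p.
\end{equation}
Otherwise, there are $k_p\ge p$ and $z_p\in V_p$ with $\|z_p\|_1=1$ which violate the inequality. Put $c_p=\|Qz_p\|$, and choose $r_p>p$ with $\|Qz_p-c_py_{r_p}\|\le1/p$. The sequence $(z_p-c_pe_{r_p})$ is flat by Lemma~\ref{onelevel}(a), while $|g_{k_p}(z_p-c_pe_{r_p})|>\e$. This is a contradiction.

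Suppose that $|g_k(e_{n_k})|>\delta>0$ for infinitely many $k$. Let $p_l$ satisfy \eqref{eqac} with $\e=2^{-l}\delta$. Among these $k$, choose $k_1<k_2<\dots$ such that $k_l\ge p_l$, $n_{k_l}>p_l$, and the functionals $b_{k_l}$ live in successive intervals above $1$. By \eqref{eqac} and the Hahn--Banach theorem, there are $x_l^*\in X^*$ with
$$ |g_{k_l}(z)-x_l^*(Qz)|\le2^{-l}\delta\,\|z\|_1,\qquad z\in V_{p_l}. $$
Taking $z=e_{n_{k_l}}$, we see that $\|x_l^*\|\ge\delta/2$. On the other hand, let $F\in\cS$. For all large $n$, Fact~\ref{factbasic}(b) gives
$$ \Big|\sum_{l\in F}\pm x_l^*(y_n)\Big|\le\Big|\sum_{l\in F}\pm b_{k_l}(Re_n)\Big|+\delta\le2\|R\|+\delta. $$
Every tail of $(y_n)$ is dense in $S_X$, so $\|\sum_{l\in F}\pm x_l^*\|\le2\|R\|+\delta$. This contradicts Lemma~\ref{index}(a).

\smallskip
\noindent\emph{Step 2: if $u_k$ is a correction on level $n_k\to\infty$, then $(u_k)$ is negligible.} All assertions about flatness in this step follow from Lemma~\ref{onelevel}(b).

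Fix a chain $\xi$. Since $g_k\to0$ weak$^*$, the sequence $(e_{\xi,l_k})$ is negligible if $l_k\to\infty$ slowly enough. The sequence $(e_{\xi,n_k}-e_{\xi,l_k})$ is flat, and so $(e_{\xi,n_k})$ is negligible.

Let $u_k^N$ be the restriction of $u_k$ to the chains of weight at most $N$. For each fixed $r$, the restrictions of $u_k^N$ to the finite set $\Gamma_r$ form a negligible sequence. Hence so do the restrictions to $\Gamma_{r_k}$ if $r_k\to\infty$ slowly enough. The remaining parts of $u_k^N$ form a flat sequence, with $C=2m_N$. Thus, $(u_k^N)$ is negligible for each $N$.

It follows that $(u_k^{N_k})$ is negligible if $N_k\to\infty$ slowly enough. The sequence $(u_k-u_k^{N_k})$ is flat, with $C=2$. Therefore, $(u_k)$ is negligible.

\smallskip
\noindent\emph{Step 3: every escaping sequence $(z_k)$ of finitely supported vectors in $B_Z$ is negligible.} Let $u_k$ be the correction given by Lemma~\ref{closing} for $z_k$, on a level $n_k\ge k$ above the support of $z_k$. Put $c_k=\|Qz_k\|$, and choose $r_k\ge k$ with $\|Qz_k-c_ky_{r_k}\|\le1/k$. By Lemmas~\ref{closing} and \ref{onelevel}, the sequence $(z_k-u_k-c_ke_{r_k})$ is flat. Steps 1 and 2 now show that $(z_k)$ is negligible.

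\smallskip
Finally, suppose that $\|(I-P_n)R\|$ does not tend to $0$. Then there are $\delta>0$, an escaping sequence $(b_k)$ in $K$ and finitely supported $z_k\in B_Z$ with $b_k(Rz_k)>\delta$. If $n_k\to\infty$ slowly enough, then $\|b_kRP_{n_k}\|\to0$. Hence the escaping sequence $((I-P_{n_k})z_k)$ is not negligible for this choice of $(b_k)$, contrary to Step 3. So $R$ is the norm limit of the finite rank operators $P_nR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}, Part 1. (The equivalences.)]
We may assume that $X\ne\{0\}$. The implication (i)$\Rightarrow$(iii) follows from Fact~\ref{factbasic}(a) and Proposition~\ref{spc}. On a space with the scalar-plus-compact property, every projection has finite rank or finite corank, and so (iii)$\Rightarrow$(ii). If $X$ contains a complemented copy of $\ell_1$, then every space having $X$ as a quotient admits a surjection onto $\ell_1$. Such a surjection splits, and the space is decomposable. This proves (ii)$\Rightarrow$(i).
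\end{proof}

By a \emph{block subspace} we mean the linear span of a sequence of non-zero vectors living in successive intervals. The next lemma is a version of the standard blocking argument of R.~C.~James, as used in \cite{GM,AT}.

\begin{lemma} \label{saturated}
If $X$ does not contain $\ell_1$, then every block subspace $U$ of $Z$ contains a normalized flat sequence.
\end{lemma}

\begin{proof}
By Fact~\ref{factbasic}(b), normalized vectors $u_k$ living in successive intervals above $1$ satisfy $\|\sum_{k\in F}c_ku_k\|\ge\frac14\sum_{k\in F}|c_k|$ for $F\in\cS$. By Lemma~\ref{index}(b), $Q$ is therefore not bounded below on any block subspace.

Fix an even $j\ge4$ and put $p_0=j$. We can choose recursively normalized vectors $u_k\in U$, functionals $b_k$ and integers $p_k$ such that $u_k$ and $b_k$ live in $(p_{k-1},p_k]$ and
$$ b_k\in K_{p_k},\quad b_k(u_k)\ge\tfrac12,\quad \|Qu_k\|\le\theta_j/j,\quad f_\zeta(u_k)=0\ \ (\zeta\in\Gamma_{p_{k-1}}). $$
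Using Fact~\ref{factstop}, split this sequence into consecutive finite groups, each of which gives a $(j-1)$-average whose integers, in the sense of Definition~\ref{def:average}, form a member of $\cG_{j-1}$. If all these averages have norm less than $\frac12$, multiply them by $2$ and repeat the procedure with the resulting sequence in $B_Z$.

We claim that an average of norm at least $\frac12$ appears in one of the first $d_j$ rounds. Otherwise, the first vector obtained after $d_j$ rounds has norm at most $1$ and has the form $m_j^2\sum_{k\le n}c_ku_k$, where $(c_k)$ is a probability vector. By induction on $d$, the points $p_k$ belonging to a vector obtained after $d$ rounds form a member of $\cH_{j,d}$. Thus, $\{p_0,\dots,p_n\}\in\cH_{j,d_j+1}\subset\cG_j$, and there is a chain $\xi$ of weight $j$ with these cuts and with increments $b_1,\dots,b_n$. It satisfies $f_\xi(u_k)\ge1/(2m_j)$ for $k\le n$. So our vector has norm at least $m_j/2>1$, and the claim follows.

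Let $x^j$ be the $(j-1)$-average provided by the claim. It lives above $j$ and satisfies $\frac12\le\|x^j\|\le1$, $\|Qx^j\|\le1/j$ and $f_\zeta(x^j)=0$ for $\zeta\in\Gamma_j$. By Lemma~\ref{onestep}, every chain $\xi$ of weight $h<j-1$ satisfies
$$ |f_\xi(x^j)|\le2\theta_{j-1}+1/m_h\le3/m_h. $$
Hence the vectors $x^j/\|x^j\|$, $j=4,6,\dots$, form a flat sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}, Part 2. (The HI case.)]
Let $X$ contain no copy of $\ell_1$, and suppose that $Z$ is not HI. By the usual perturbation argument, there are block subspaces $U$ and $V$ with $U\cap V=\{0\}$ for which the projection $T:U+V\to U$ along $V$ is bounded. Lemma~\ref{saturated} gives normalized flat sequences $(u_k)$ in $U$ and $(v_k)$ in $V$. We may assume that $u_1,v_1,u_2,v_2,\dots$ live in successive intervals above $1$.

Choose $b_k',b_k''\in K$ living in the intervals of $u_k$ and $v_k$, respectively, with $b_k'(u_k)\to1$ and $b_k''(v_k)\to1$. Then $b_k=\frac12(b_k'-b_k'')$ belongs to $K$, and
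$$ b_k(u_k+v_k)\to0,\qquad b_k\big(T(u_k+v_k)\big)\to\tfrac12. $$
This contradicts Proposition~\ref{rigid}.
\end{proof}

\section{Amalgamations of spaces without complemented copies of $\ell_1$}

It remains to cover an analytic set by one space. We use a space of sections over a compactified tree, arranged so that the fibres over the added points are finite-dimensional. The averaging argument in the proof goes back to \cite{Kw,Bou}. It was applied to spaces $C(L,X)$ by E.~Saab and P.~Saab \cite{SS}.

\begin{proposition} \label{bundle}
Let $\cC$ be an analytic set of separable Banach spaces with no complemented copy of $\ell_1$. There is a separable Banach space $Y$ with no complemented copy of $\ell_1$ which admits a metric surjection onto every member of $\cC$.
\end{proposition}

\begin{proof}
We may assume that $\cC\ne\emptyset$. By the Kuratowski--Ryll-Nardzewski theorem \cite[(12.13)]{Ke}, one can assign to each subspace $X$ of $C([0,1])$, in a Borel way, a dense sequence in $B_X$. The sequences assigned to members of $\cC$ form an analytic subset of $C([0,1])^\N$, and so a continuous image of $\N^\N$. Hence there are continuous maps $x_i:\N^\N\to B_{C([0,1])}$ such that the spaces $X_\tau=\overline{\operatorname{span}}\{x_i(\tau):i\in\N\}$, $\tau\in\N^\N$, are exactly the members of $\cC$.

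Let $\Sigma=\N^{<\N}\cup\N^\N$, and for $t\in\N^{<\N}$ let $[t]$ be the set of all $s\in\Sigma$ which extend $t$. The sets $[t]$ and their complements generate a compact metrizable topology on $\Sigma$. Its clopen sets are the finite Boolean combinations of the sets $[t]$. Let $Y$ be the closed linear span, in the space of bounded continuous maps $\N^\N\to C([0,1])$ with the supremum norm, of the maps
$$ \mathbf{1}_{[t]}\,x_i,\qquad t\in\N^{<\N},\ i\le|t|. $$
This space is separable. It is invariant under multiplication by $\mathbf{1}_A$ for every clopen $A\subset\Sigma$, and it is the $\ell_\infty$-sum of $\mathbf{1}_AY$ and $\mathbf{1}_{\Sigma\setminus A}Y$.

For $s\in\Sigma$, let $Y_s$ be the closure of the set of those $y\in Y$ for which $\mathbf{1}_Ay=0$ for some clopen $A\ni s$. The norm of the class of $y$ in $Y/Y_s$ is $\inf_{A\ni s}\|\mathbf{1}_Ay\|$. If $s\in\N^\N$, this equals $\|y(s)\|$ by continuity. So evaluation at $s$ identifies $Y/Y_s$ isometrically with $X_s$, and it is a metric surjection. If $s\in\N^{<\N}$, then $\mathbf{1}_{[t]}x_i\in Y_s$ unless $t$ is an initial segment of $s$, and so $Y/Y_s$ is finite-dimensional. In either case, the annihilator $Y_s^\perp\subset Y^*$ does not contain $c_0$.

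Let $(\varphi_n)$ be a sequence in $Y^*$ with $\|\sum_{n\le N}\pm\varphi_n\|\le1$ for all $N$ and all signs. By Fact~\ref{factbp}, it is enough to show that $\|\varphi_n\|\to0$. For $\varphi\in Y^*$, write $\varphi_A(y)=\varphi(\mathbf{1}_Ay)$. The set function $A\mapsto\|\varphi_A\|$ is additive on clopen sets. Hence there is a finite Borel measure $\mu$ on $\Sigma$ with
$$ \mu(A)=\sum_n2^{-n}\|(\varphi_n)_A\|\qquad\text{for clopen }A. $$
Take a refining sequence of finite clopen partitions of $\Sigma$ with mesh tending to $0$, and let $A_l(s)$ be the member of the $l$-th partition which contains $s$. For $\mu$-almost every $s$, we can define
$$ \varphi_n^{s,l}=\frac{(\varphi_n)_{A_l(s)}}{\mu(A_l(s))},\qquad\text{so that}\qquad\|\varphi_n^{s,l}\|\le2^n. $$
For each $n$ and $y\in Y$, the functions $s\mapsto\varphi_n^{s,l}(y)$ form a bounded martingale in $l$. Since $Y$ is separable, for almost every $s$ the weak$^*$ limits $\varphi_n^s=\lim_l\varphi_n^{s,l}$ exist for all $n$. They belong to $Y_s^\perp$, and $\varphi_n(y)=\int\varphi_n^s(y)\,d\mu(s)$. Therefore,
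\begin{equation} \label{eqint}
\|\varphi_n\|\le\int\|\varphi_n^s\|\,d\mu(s).
\end{equation}

For all signs $\e_n$ and every $l$, additivity gives
$$ \int\Big\|\sum_{n\le N}\e_n\varphi_n^{s,l}\Big\|\,d\mu(s)=\Big\|\sum_{n\le N}\e_n\varphi_n\Big\|\le1. $$
By Fatou's lemma and weak$^*$ lower semicontinuity of the norm, the same bound holds with $\varphi_n^s$ in place of $\varphi_n^{s,l}$. The averages $\mathbb{E}\|\sum_{n\le N}\e_n\varphi_n^s\|$ increase with $N$, so their supremum $M(s)$ is integrable. We have $\|\varphi_n^s\|\le M(s)$. Wherever $M(s)<\infty$, Fact~\ref{factkw}, applied in $Y_s^\perp$, gives $\|\varphi_n^s\|\to0$. By \eqref{eqint} and dominated convergence, $\|\varphi_n\|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmamalg}]
To prove (ii)$\Rightarrow$(iii), apply Theorem~\ref{thmmain} to the space $Y$ from Proposition~\ref{bundle}. The space in (iii) is indecomposable, so $\ell_1$ is not its quotient, and (i) follows.

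Finally, let $Y$ be a space as in (i). Then $\ell_1$ is not a quotient of $Y$, and so no quotient of $Y$ contains a complemented copy of $\ell_1$. A subspace $X$ of $C([0,1])$ is a quotient of $Y$ if and only if there are an operator $S:Y\to C([0,1])$ of norm at most $1$ and an $r\in\N$ such that $SY\subset X$ and $B_X\subset\overline{S(rB_Y)}$. These inclusions can be tested on countable dense sets, so they define a Borel condition on $(S,X)$ when the operators carry the strong operator topology. Thus, the quotients of $Y$ form an analytic set, and this set satisfies (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} D.~E.~Alspach and S.~A.~Argyros, \emph{Complexity of weakly null sequences}, Dissertationes Math. 321 (1992).

\bibitem{ADel} S.~A.~Argyros and I.~Deliyanni, \emph{Examples of asymptotic $\ell_1$ Banach spaces}, Trans. Amer. Math. Soc. 349 (1997), 973--995.

\bibitem{AD} S.~A.~Argyros and P.~Dodos, \emph{Genericity and amalgamation of classes of Banach spaces}, Adv. Math. 209 (2007), 666--748.

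\bibitem{AF} S.~A.~Argyros and V.~Felouzis, \emph{Interpolating hereditarily indecomposable Banach spaces}, J. Amer. Math. Soc. 13 (2000), 243--294.

\bibitem{seven} S.~A.~Argyros, D.~Freeman, R.~Haydon, E.~Odell, Th.~Raikoftsalis, Th.~Schlumprecht and D.~Zisimopoulou, \emph{Embedding uniformly convex spaces into spaces with very few operators}, J. Funct. Anal. 262 (2012), 825--849.

\bibitem{AH} S.~A.~Argyros and R.~G.~Haydon, \emph{A hereditarily indecomposable $\mathcal{L}_\infty$-space that solves the scalar-plus-compact problem}, Acta Math. 206 (2011), 1--54.

\bibitem{AM} S.~A.~Argyros and P.~Motakis, \emph{The scalar-plus-compact property in spaces without reflexive subspaces}, Trans. Amer. Math. Soc. 371 (2019), 1887--1924.

\bibitem{AR} S.~A.~Argyros and Th.~Raikoftsalis, \emph{The cofinal property of the reflexive indecomposable Banach spaces}, Ann. Inst. Fourier 62 (2012), 1--45.

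\bibitem{AT} S.~A.~Argyros and A.~Tolias, \emph{Methods in the theory of hereditarily indecomposable Banach spaces}, Mem. Amer. Math. Soc. 170 (2004), no.~806.

\bibitem{BP} C.~Bessaga and A.~Pe\l czy\'nski, \emph{On bases and unconditional convergence of series in Banach spaces}, Studia Math. 17 (1958), 151--164.

\bibitem{Bou} J.~Bourgain, \emph{An averaging result for $c_0$-sequences}, Bull. Soc. Math. Belg. 30 (1978), 83--87.

\bibitem{D1} P.~Dodos, \emph{On classes of Banach spaces admitting ``small'' universal spaces}, Trans. Amer. Math. Soc. 361 (2009), 6407--6428.

\bibitem{D2} P.~Dodos, \emph{Quotients of Banach spaces and surjectively universal spaces}, Studia Math. 197 (2010), 171--194.

\bibitem{GM} W.~T.~Gowers and B.~Maurey, \emph{The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993), 851--874.

\bibitem{HJ} J.~Hoffmann-J\o rgensen, \emph{Sums of independent Banach space valued random variables}, Studia Math. 52 (1974), 159--186.

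\bibitem{Ke} A.~S.~Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem{K1} O.~Kurka, \emph{Amalgamations of classes of Banach spaces with a monotone basis}, arXiv:1504.06862.

\bibitem{K2} O.~Kurka, \emph{Zippin's embedding theorem and amalgamations of classes of Banach spaces}, arXiv:1507.03899.

\bibitem{Kw} S.~Kwapie\'n, \emph{On Banach spaces containing $c_0$}, Studia Math. 52 (1974), 187--188.

\bibitem{MPS} A.~Manoussakis, A.~Pelczar-Barwacz and M.~\'Swi\c{e}tek, \emph{Unconditionally saturated Banach space with the scalar-plus-compact property}, arXiv:1609.06506.

\bibitem{MR} B.~Maurey and H.~P.~Rosenthal, \emph{Normalized weakly null sequence with no unconditional subsequence}, Studia Math. 61 (1977), 77--98.

\bibitem{Pt} V.~Pt\'ak, \emph{A combinatorial lemma on the existence of convex means and its application to weak compactness}, Proc. Sympos. Pure Math. 7, Amer. Math. Soc., 1963, 437--450.

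\bibitem{SS} E.~Saab and P.~Saab, \emph{A stability property of a class of Banach spaces not containing a complemented copy of $\ell_1$}, Proc. Amer. Math. Soc. 84 (1982), 44--46.

\bibitem{Sch} Th.~Schlumprecht, \emph{An arbitrarily distortable Banach space}, Israel J. Math. 76 (1991), 81--95.

\end{thebibliography}

\end{document}
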